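\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\leg}{\Lambda}
\newcommand{\arc}{\mathcal{A}}
\newcommand{\ch}{\mathcal{C}}
\newcommand{\dfn}[1]{\textbf{#1}}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Exact Lagrangian Fillings Are Ribbon, Orientable or Not}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every exact Lagrangian filling of a Legendrian link in the standard contact $S^3$ is a ribbon surface, assuming neither orientability nor decomposability. We also find a substitute for quasipositivity that needs no orientation: a grid diagram of size $n$ determines an element of a right-angled Coxeter group, and a filling $L$ factors this element into $n-2\chi(L)$ conjugates of positive triangles. For disks the condition is also sufficient. This characterizes Lagrangian slice knots in terms of any one grid diagram and places their recognition in NP.
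\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

What can an exact Lagrangian filling $L\subset B^4$ look like, and what does it force upon its Legendrian boundary $\leg\subset S^3$? When $L$ is orientable, there is a strong answer. A small perturbation makes $L$ symplectic \cite{E}, and a theorem of Boileau and Orevkov \cite{BO} then identifies it with a quasipositive surface. Hence $L$ is ribbon and $\leg$ is quasipositive; see \cite{HS}. This argument needs an orientation from its first step.

Non-orientable fillings are nevertheless plentiful. Chen, Crider-Phillips, Reinoso, Sabloff, and Yao \cite{CCRSY} construct one for every plus-adequate knot that is not positive, and more examples appear in \cite{CST,HM}. They also carry over part of the orientable theory, including the formula $\tb(\leg)=-\chi(L)-e(L)$, where $e$ is the normal Euler number, and the sharpness of the Kauffman bound. Their finer obstructions, like that of Atiponrat \cite{At}, apply only to decomposable fillings, which are ribbon by construction, and they find no counterpart to quasipositivity. The ribbon property is not a formal consequence of the Lagrangian condition, since it fails for some Lagrangian concordances \cite{DR}.

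In this paper, we extend both consequences of the Boileau--Orevkov theorem to all exact fillings. The first extends as it stands.

\begin{thm}\label{thm:ribbon}
Every exact Lagrangian filling of a Legendrian link in $(S^3,\xi_0)$ is a ribbon surface. More precisely, it is obtained from a quasipositive surface by attaching bands.
\end{thm}

The second must be reformulated, as the figure-eight knot is fillable. We replace braids by grid diagrams. An \dfn{arc presentation} $\arc$ of size $n$ consists of two $n$-element subsets $A,B$ of the unit circle and, for each $a\in A$, a chord $c(a)$ joining two points of $B$, such that each $b\in B$ lies on exactly two of these chords. It determines a Legendrian link $\leg_\arc$, namely the union of the arcs
\[
\{(a\cos s,\,b\sin s): 0\le s\le \pi/2\}\subset S^3,\qquad b\in c(a),
\]
with its corners smoothed. Every Legendrian link arises in this way \cite{DP,DP2}. We always require each component to use at least three points of $A$, which a stabilization of the grid achieves without changing the Legendrian type.

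Let $W_B$ be the right-angled Coxeter group with one involution $x_{ij}=x_{ji}$ for every chord with endpoints $i,j\in B$, where two generators commute if their chords are disjoint. Let $g(\arc)\in W_B$ be the product of the $x_{c(a)}$ in the counterclockwise order of $A$; it is defined up to conjugacy. A \dfn{positive triangle} is an element $x_{ik}x_{jk}x_{ij}$, where $i,j,k\in B$ are in counterclockwise order.

\begin{thm}\label{thm:qp}
If $\leg_\arc$ has an exact Lagrangian filling $L$, then $g(\arc)$ is a product of $n-2\chi(L)$ conjugates of positive triangles.
\end{thm}

This holds for \emph{every} arc presentation of the link, and the triangles assemble into a surface homeomorphic to $L$; see Theorem~\ref{thm:chart}. For disks, the obstruction is complete.

\begin{thm}\label{thm:slice}
A Legendrian knot $\leg_\arc$ bounds a Lagrangian disk if and only if $g(\arc)$ is a product of $n-2$ conjugates of positive triangles.
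\end{thm}

\begin{cor}\label{cor:np}
The problem of deciding whether the Legendrian knot given by a grid diagram bounds a Lagrangian disk is in NP.
\end{cor}

Lagrangian slice knots were tabulated by Cornwell, Ng, and Sivek \cite{CNS}. Recently, Breen, Roy, and Wang \cite{BRW} proved that they are regularly slice, and Breen and Zupan \cite{BZ} characterized them among knots with star-shaped ribbon disks. By work of Mark and Tosun \cite[Corollary 2.10]{MT}, Lagrangian sliceness can be phrased as quasipositivity of a transverse pushoff, and decision problems for quasipositivity are studied by Kegel and Ren \cite{KR}. The point of Corollary~\ref{cor:np} is the complexity bound. Beyond disks we do not obtain a characterization: the converse of Theorem~\ref{thm:qp} holds under an area condition (Proposition~\ref{prop:construct}), but not in general (Example~\ref{ex:unknot}).

To prove these results, we reflect $L$ into a closed hyperbolic Lagrangian in a branched cover of $S^2\times S^2$ and stretch the neck along it. Exactness and an index count force the holomorphic fibers to break over a trivalent graph, from which we read off the factorization. The broken fibers also supply symplectic half-disks along which $L$ compresses to an orientable surface. The study of a Lagrangian through the degeneration of a holomorphic foliation follows Hind \cite{H} and Dimitroglou Rizell, Goodman, and Ivrii \cite{DGI}; Thomson \cite{T} applied it to fillings of the Hopf link by closing them up into tori.

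Section~\ref{sec:background} puts fillings into a normal form at infinity and introduces the diagrams that encode factorizations. The holomorphic curve theory is developed in Section~\ref{sec:foliation}. Theorems~\ref{thm:qp} and \ref{thm:ribbon} are proved in Sections~\ref{sec:chart} and \ref{sec:ribbon}, respectively. Section~\ref{sec:construct} turns to constructions and proves Theorem~\ref{thm:slice} and Corollary~\ref{cor:np}.

\section{Background Notions}
\label{sec:background}

This section fixes conventions for fillings and sets up the combinatorics. We use coordinates $(z,w)$ on $\cc^2$, write $D\subset\cc$ for the closed unit disk, and set $\lambda=\frac12r^2d\theta$ on $\cc$.

\subsection{Fillings and Ribbon Surfaces}

A \dfn{filling} of $\leg$ is a properly embedded surface $L\subset\cc^2$ that agrees with the cone on $\leg$ outside a compact set and on which $\lambda\oplus\lambda$ is exact. This includes exact fillings in the symplectization. We identify $L$ with its intersection with a large ball. It has no closed components \cite{G}.

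A surface in the $4$-ball is \dfn{ribbon} if, after a diffeomorphism of the ball, the radius restricts to a Morse function on it with no interior maximum. Quasipositive surfaces are ribbon, and attaching bands along the boundary preserves the ribbon property.

\begin{thm}[\cite{BO}]\label{thm:bo}
A properly embedded symplectic surface in a star-shaped ball in $\cc^2$, whose boundary is positively transverse to the contact structure, is a quasipositive surface up to diffeomorphism of the ball.
\end{thm}

The theorem is usually stated for the round ball. The version above follows by extending the surface radially.

\subsection{Product Ends}

A \dfn{tail} for two points $b,b'\in\partial D$ is a properly embedded line $\delta\subset\cc$ that agrees with $\rr_+b\cup\rr_+b'$ outside a compact set and satisfies $\int_\delta\lambda=0$. The last condition can always be met by adding a bump far out along one ray. Given $\arc$, choose a tail $\delta_a$ for each chord $c(a)$, and a tail $\gamma_b$ for the two points of $A$ whose chords contain $b$. A properly embedded Lagrangian $L$ has \dfn{product ends} if, for some $R$,
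\[
L\cap\{|z|\ge R\}=\bigcup_{a}[R,\infty)a\times\delta_a,\qquad
L\cap\{|w|\ge R\}=\bigcup_{b}\gamma_b\times[R,\infty)b .
\]

\begin{lem}\label{lem:ends}
For any choice of tails, a filling of $\leg_\arc$ can be converted into an exact Lagrangian with product ends of the same smooth type, and conversely.
\end{lem}

\begin{proof}
Write $\delta_a^*\lambda=df$ with $f$ compactly supported. For any positive function $\sigma$, the map
\[
(r,s)\longmapsto\Bigl(\sqrt{2r}\,a\,e^{-i\sigma'(r)f(s)},\ \sqrt{\sigma(r)}\,\delta_a(s)\Bigr)
\]
pulls the symplectic form back to $-\sigma'dr\wedge df+\sigma'dr\wedge df=0$. For large $|s|$, its image lies in the quadrants $\rr_+a\times\rr_+b$ with $b\in c(a)$. When $\sigma'$ and $\sigma/r$ are small, the rest of the image lies in a thin cone about $\rr_+a\times\{0\}$. These pieces and their analogues for the $\gamma_b$ then fit together along the quadrants into an embedded Lagrangian end.

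For $\sigma=\epsilon r$, this end is the cone on the smoothed link $\leg_\arc$. Its Legendrian type does not depend on the tails, as any two tails are isotopic through tails. For constant $\sigma$, it is a dilate of the product end. Let $\sigma$ pass from one form to the other at large $r$, with $0\le\sigma'\le\epsilon$, and dilate the result. Only a collar has changed, so exactness is preserved.
\end{proof}

\subsection{Charts}

Factorizations in $W_B$ are best drawn as planar diagrams, which we name after Kamada's charts of braided surfaces \cite{K}.

\begin{defn}\label{defn:chart}
A \dfn{chart} for $\arc$ is a finite graph $\ch$, drawn in $D$ and with edges labeled by chords of $B$, such that:
\begin{enumerate}
\item $\ch$ meets $\partial D$ exactly in its univalent vertices. These are the points of $A$, and the edge at $a$ has label $c(a)$.
\item Every other vertex is trivalent, and its three labels are the sides of a triangle.
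\item Each edge is an embedded arc with no vertex in its interior. The interiors of two edges meet in finitely many points, called \dfn{crossings}, and only if their labels are disjoint.
\item For each $b\in B$, the edges whose labels contain $b$ form a single arc $\Gamma_b$.
\end{enumerate}
A trivalent vertex is \dfn{positive} if its labels, read counterclockwise, spell a positive triangle. A chart is positive if all of its trivalent vertices are.
\end{defn}

The \dfn{surface of the chart} is the union $S(\ch)\subset D\times D$ of the bands $(\text{edge})\times(\text{label})$ and the solid triangles over the trivalent vertices. It is homotopy equivalent to the abstract graph, so the number of trivalent vertices is
\begin{equation}\label{eq:t}
t=n-2\chi(S(\ch)).
\end{equation}

\begin{thm}\label{thm:chart}
If $L$ is a filling of $\leg_\arc$, then $\arc$ has a positive chart whose surface is homeomorphic to $L$.
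\end{thm}

This implies Theorem~\ref{thm:qp}. Indeed, the labels met by a generic loop in $D$ spell an element of $W_B$, which by (3) is unchanged under homotopies that avoid the vertices. Now write $\partial D$ as a product of $t$ loops, one around each trivalent vertex.

\begin{ex}\label{ex:torus}
Number $A$ and $B$ counterclockwise by $\zz/n$, with $n\ge5$ odd, and let $c(a_j)=\{j,j+2\}$. This presents the torus knot $T(2-n,2)$. Join each $a_j$ to an inner circle by a spoke, and label the arc between spokes $j$ and $j+1$ by $\{j+1,j+2\}$. The result is a positive chart whose surface is a M\"obius band.
\end{ex}

\begin{ex}\label{ex:unknot}
Take $n=5$ above and multiply all labels by $2$. The chart is still positive, but it now presents an unknot. A filling by a M\"obius band would make $\tb$ even, whereas fillable knots maximize $\tb$ \cite{CCRSY}. Thus a positive chart need not come from a filling.
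\end{ex}

\section{Holomorphic Foliations Adapted to a Filling}
\label{sec:foliation}

Fix an exact Lagrangian $L$ with product ends, scaled so that $R<1$. Then $L_0=L\cap(D\times D)$ is a compact surface with $2n$ corners, bounded by \dfn{$a$-sides} in $\{a\}\times D$ and \dfn{$b$-sides} in $D\times\{b\}$. In this section, we close up $L_0$ by reflecting it in its sides and then determine how a foliation by holomorphic curves breaks along the result.

\subsection{Closing Up the Filling}

Let $\Sigma_1\to S^2=\cc\cup\{\infty\}$ be the double cover branched over $A\cup\{\infty\}$, and also over the point $3$ if parity requires it. Define $\Sigma_2$ in the same way from $B$. The group $G=(\zz/2)^2$ acts on $Y=\Sigma_1\times\Sigma_2$ with quotient $X=S^2\times S^2$. Let $\iota\in G$ be the involution of the second factor, and put $E_w=S^2\times\{w\}\subset X$.

Pull back to $\Sigma_1$ an area form on $S^2$ that is standard on $2D$. Near each branch point, take a coordinate $\zeta$ in which the involution is $-1$; over $a\in A$, take it so that $z=a(1-\zeta^2)$. Adding a small multiple of $d(\kappa(|\zeta|)\zeta^*\lambda)$, with $\kappa$ a cutoff function, makes the form non-degenerate. Do the same on $\Sigma_2$, and let $\omega$ be the product form on $Y$.

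The preimage $\tilde L\subset Y$ of $L_0$ is a smooth closed Lagrangian made of four copies of $L_0$. Each side lifts to a circle, which we call a \dfn{mirror}, and near a mirror $\tilde L$ is the product of that circle with the real $\zeta$-axis. The $1$-forms added above vanish on this axis. Hence, on the preimage of $\cc^2$, the form $\omega$ has a primitive that is exact on $\tilde L$.

Let $R_a=[1,\infty]a$. Let $\Omega_1$ be the open disk obtained from $\{|z|<2\}$ by deleting the rays $R_a$ and rounding the corners on $|z|=2$. Define $R_b$ and $\Omega_2$ likewise. The \dfn{barrier curves} are the lifts to $Y$ of the spheres $\{z\}\times S^2$ with $z\notin\Omega_1$, which we call vertical, and of the spheres $E_w$ with $w\notin\Omega_2$, which we call horizontal. They meet $\tilde L$ only in the mirrors.

Near each branch point over $A$ or $B$, choose Darboux coordinates $(x,y)$ in which the involution is $-1$ and the two axes are the real and imaginary $\zeta$-axes. Thus the ray lifts to $\{x=0\}$. Near the mirrors, $\tilde L$ has product Weinstein neighborhoods with $y$ dual to $x$, and these may be chosen to agree at the corners. Extend them to an equivariant Weinstein neighborhood of $\tilde L$.

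A component of $L_0$ with $2m$ corners has $m\ge3$, so its orbifold Euler characteristic $\chi-m/2$ is negative. Therefore $\tilde L$ has an invariant hyperbolic metric, and the mirrors are geodesics. After an equivariant diffeomorphism, we may assume that $x$ is the signed distance from the mirror. Write $U_\epsilon$ for the cotangent disk bundle of radius $\epsilon$, and also for its image in $X$. In a fixed small disk bundle $U$, the barrier curves are the surfaces $\{x=0,\ y=\text{const}\}$. Each consists of the covectors along a mirror that have a given normal component.

Choose a smooth function $\rho>0$ on $[0,\infty)$, constant near $0$, with $\rho(s)=s$ for $s\ge1$. For large $N$, the Levi-Civita splitting defines an invariant compatible almost complex structure on $U$ by
\[
J_N(v^{\mathrm{vert}})=\frac{N}{\rho(N|p|)}\,v^{\mathrm{hor}},
\]
where $p$ denotes the covector. The normal to a geodesic is parallel, so along any geodesic the covectors with a given normal component form a $J_N$-holomorphic curve. We may therefore extend $J_N$ over $Y$, invariantly, compatibly, and independently of $N$, so that all barrier curves are holomorphic. We take the extension to be generic away from $U$ and the barrier curves.

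Outside $U_{1/N}$, the structure $J_N$ agrees with a fixed structure $J_\infty$ on $Y\setminus\tilde L$ that is cylindrical near $\tilde L$. Up to diffeomorphism, $(J_N)$ is thus a neck-stretching sequence, and the compactness theorems of \cite{BEHWZ,CM} apply. The Reeb orbits are the oriented closed geodesics of $\tilde L$. They are hyperbolic, none is contractible in $U$, and no two are homotopic.

\subsection{Leaves}

Let $\tilde P$ be an embedded $\iota$-invariant holomorphic curve, closed or asymptotic to Reeb orbits, that is transverse to the fixed set of $\iota$. Let $P=\tilde P/\iota$. The invariant deformations of $\tilde P$ are governed by the Cauchy--Riemann operator on invariant sections of its normal bundle $\nu$. Since $\iota$ acts trivially on $\nu$ at the fixed points, $\nu$ and the asymptotic operators are pulled back from $P$. After an equivariant deformation through Fredholm operators, so is the operator itself. The Riemann--Roch formula on $P$ (see \cite{W}) gives its index as
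\begin{equation}\label{eq:rr}
\ind=\chi(P)+\tfrac12\mu(\nu).
\end{equation}
Here $\mu(\nu)$ is the Maslov number of $\nu$ relative to the unstable line fields along the orbits, or twice the degree if $\tilde P$ is closed.

Given an invariant compatible $J$, a \dfn{leaf} is a connected, embedded, $\iota$-invariant $J$-holomorphic curve in the class $[\mathrm{pt}\times\Sigma_2]$. The next lemma is an equivariant form of Gromov's theorem \cite{G}.

\begin{lem}\label{lem:foliation}
The leaves are the fibers of a smooth fibration of $Y$, and the preimage of $E_\infty$ is a section.
\end{lem}

\begin{proof}
Let $g$ be the genus of $\Sigma_2$. The surfaces fixed by the two factor involutions are $J$-holomorphic. A leaf has genus $g$ by adjunction, and it meets each of the $2g+2$ surfaces fixed by $\iota$ once, so its quotient is a sphere. Distinct leaves are disjoint by positivity of intersections.

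By \eqref{eq:rr}, a leaf has index $2$. Its normal bundle has degree zero, so a non-zero element of the kernel vanishes nowhere. The kernel therefore has dimension at most $2$, and the operator is onto. It follows that nearby leaves foliate a neighborhood and persist under small changes of $J$.

Next, consider a Gromov limit of leaves. The class $[\omega]$ is dual to a positive combination of the fixed surfaces over $z=\infty$ and $w=\infty$. Every component of the limit meets both non-negatively, and the total intersection numbers are $0$ and $1$. So there is just one non-constant component, and it is simple. On its normalization, $\iota$ induces an involution with $2g+2$ fixed points, which forces the genus to be at least $g$. By adjunction, the limit is embedded, and hence is a leaf.

Along a path $J_s$ starting at the product structure, the pairs $(s,q)$ such that a $J_s$-leaf passes through $q$ thus form a non-empty, open, and closed subset of $[0,1]\times Y$.
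\end{proof}

We describe curves by their images in $X$, with the understanding that smoothness and convergence refer to lifts. For $J_N$, let $F^N_z\subset X$ be the leaf through $(z,\infty)$, and let $\pi_N\colon X\to S^2$ send $F_z^N$ to $z$. If $z\notin\Omega_1$, then $F^N_z=\{z\}\times S^2$, so all other leaves lie in $\Omega_1\times S^2$.

Each leaf is a sphere that meets $E_w$ exactly once for $w\notin\Omega_2$. In particular, it meets $S^2\times R_b$ in an arc, the \dfn{$b$-slit}, which starts at a \dfn{marked point} on $E_b$. The part of the leaf over $\Omega_2$ is a disk, around which the marked points appear in the cyclic order of $B$.

\subsection{Limits of Leaves}

\begin{lem}\label{lem:limit}
After passing to a subsequence of $(J_N)$, there is a partition of $X\setminus L_0$ into punctured spheres $P_z\ni(z,\infty)$, $z\in S^2$, that lift to embedded $J_\infty$-holomorphic curves and have the following properties.
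\begin{enumerate}
\item If $z_N\to z$, then $F^N_{z_N}\to P_z$ smoothly on compact subsets of $X\setminus L_0$.
\item The punctures of $P_z$ are indexed by disjoint subsets of $B$, the \dfn{clusters} of $z$, each with at least two elements. A point $b$ lies in a cluster if and only if $P_z$ misses $E_b$.
\item For each $z$ and all small $\epsilon$, there is a neighborhood $V$ of $z$ such that, for $z'\in V$ and large $N$, the leaf $F^N_{z'}$ is transverse to $\partial U_\epsilon$ and meets $U_\epsilon$ in one disk for each cluster $C$ of $z$. This \dfn{cluster disk} contains an initial segment of the $b$-slit if $b\in C$, and it meets the slits nowhere else.
\end{enumerate}
The only cluster of $a\in A$ is $c(a)$, and no other point outside $\Omega_1$ has a cluster.
\end{lem}

\begin{proof}
The leaves of $J_N$ form a compact subset of the space of closed subsets of $Y$. Pass to a subsequence along which these subsets converge in the Hausdorff metric. Any limit of leaves along a further subsequence is then a limit along the whole sequence, so any two limits can be approximated using the same values of $N$.

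Consider the top level of a building that arises as a limit of leaves over $\Omega_1$. It has only negative ends. Since $\tilde L$ is exact, Stokes' theorem shows that every non-constant component meets $E_\infty$. Hence there is exactly one such component $P$, and its lift is simple and $\iota$-invariant.

The same reasoning applies with the two factors exchanged, and a limit of the resulting horizontal leaves passes through any given point of $P$. At a singular point of $P$, the two limits would meet with multiplicity at least two. These intersections would persist, although the approximating curves have intersection number one. So $P$ is embedded, and as it has multiplicity one, the leaves converge to it smoothly. In the same way, two different limits $P,P'$ are disjoint, since an intersection would persist between distinct leaves. Every point of $X\setminus L_0$ lies on a limit of the leaves through it. This gives the partition and (1). The last sentence of the lemma holds because the leaves concerned do not depend on $N$.

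The geodesics at the punctures of $P_z$ are transverse to the $b$-mirrors. For $z\in A$, the geodesic is an $a$-mirror. For $z\in\Omega_1$, the curve $P_z$ avoids the vertical barrier curves, which fill the part of $U$ over the $a$-mirrors. Its geodesics therefore cross no $a$-mirror, and so none of them runs along a $b$-mirror.

For $w\in R_b\setminus\{b\}$, the sphere $E_w$ misses $L_0$, so it meets $P_z$ exactly once. As $w\to b$, the intersection point either converges to a point of $P_z\cap E_b$ or leaves through a puncture. In the second case, we put $b$ in the cluster of that puncture. By the previous paragraph, for small $\epsilon$ this arc crosses $\partial U_\epsilon$ once and transversely in the second case, and not at all in the first. By (1), the same is true of the slits of $F^N_{z'}$, and $F^N_{z'}\setminus U_\epsilon$ is connected, with one boundary circle for each puncture. The rest of this sphere consists of disks, which proves (3).

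Finally, a cluster disk with at most one marked point would lift to a disk in $U$, making a closed geodesic contractible. This completes (2).
\end{proof}

\subsection{The Size of Clusters}

Define the \dfn{weight} of $z$ to be $\sum(|C|-1)$, summed over its clusters. Let $K$ be the set of points of positive weight, and $Z$ the set of points of weight $2$. Applying Lemma~\ref{lem:limit}(3) at $z$ and, with a smaller $\epsilon$, at a nearby point $z'$, we see that every cluster of $z'$ is contained in a cluster of $z$. Thus the weight is upper semicontinuous, and nearby points of equal weight have equal clusters.

\begin{lem}\label{lem:index}
No point has weight greater than $2$, and $Z$ is finite. Each point of $K\setminus(Z\cup A)$ has a neighborhood in $K$ that embeds in $\rr$.
\end{lem}

\begin{proof}
Let $z\in K\cap\Omega_1$, and let $\tilde P$ be a lift of $P_z$. Let $\tilde F$ be a nearby leaf in $Y$, and put $T=\tilde F\cap U_\epsilon$. Then $\chi(T)=\sum(2-|C|)$. Along an orbit, the plane spanned by the Reeb and unstable directions is Lagrangian and transverse to the cotangent fibers. This boundary condition is therefore homotopic to the horizontal distribution, which extends over $T$. So the Maslov number of $TY$ over $\tilde P$ equals $2c_1(\tilde F)=2\chi(\tilde F)$. The tangent bundle of $\tilde P$ accounts for $2\chi(\tilde P)$, leaving $\mu(\nu)=2\chi(T)$. As $P_z$ has one puncture for each cluster, \eqref{eq:rr} becomes
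\[
\ind=2-\sum(|C|-1).
\]

The curve $\tilde P$ passes through the region where $J_\infty$ was chosen generically. There $G$ acts freely, and $\tilde P$ meets the orbit of a small ball only in two disks exchanged by $\iota$. The usual Sard--Smale argument \cite{W}, with perturbations supported in that ball and extended equivariantly, shows that all such curves are regular as invariant curves. Hence the weight is at most $2$, and the moduli space of invariant curves near $\tilde P$ is a manifold whose dimension is $2$ minus the weight.

Suppose that $z_m\to z$ and that all these points have the same clusters. By Lemma~\ref{lem:limit}, $P_{z_m}\to P_z$ on compact sets, and $P_{z_m}\cap U_\epsilon$ lifts to a union of annuli. The curves have uniformly bounded energy, being limits of leaves. The lower levels of a limiting building contain no planes, since no orbit is contractible, so they consist of cylinders. These are trivial, since no two orbits are homotopic. Thus $P_{z_m}\to P_z$ in the moduli space. It follows that the compact set $Z$ is discrete. Near a point of weight one, it follows that $K$ injects continuously into a $1$-manifold.
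\end{proof}

\section{The Chart of a Filling}
\label{sec:chart}

We prove Theorem~\ref{thm:chart} in three steps. We find a chart inside $K$, identify its surface by homology, and then use a self-intersection number to show that every vertex is positive.

\subsection{Finding the Chart}

Identify $\Omega_1\cup A$ with $(\operatorname{int}D)\cup A$ by an orientation-preserving homeomorphism fixing $A$.

\begin{prop}\label{prop:find}
The set $K$ contains a chart $\ch$ for $\arc$. Its trivalent vertices and crossings lie in $Z$, and at each point of an edge the label is contained in a cluster.
\end{prop}

\begin{proof}
Let $K_b\subset K$ be the set of points with a cluster containing $b$. The map $X\setminus L_0\to S^2$ that sends $P_z$ to $z$ is continuous by Lemma~\ref{lem:limit}(1). It restricts to a bijection from the open disk $E_b\setminus L_0$ onto $S^2\setminus K_b$, which is a homeomorphism by invariance of domain. Hence $K_b$ is compact and connected, and its complement is connected.

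Away from the finite set $Z\cup A$, the continuum $K_b$ is locally a closed subset of $\rr$, and so, being connected, it is locally an interval. A continuum that is locally connected outside a finite set is locally connected, and hence arcwise connected \cite[Corollary 5.13 and Theorem 8.23]{N}. Choose an arc $\Gamma_b\subset K_b$ joining the two points of $A\cap K_b$.

We claim that the mod $2$ cycle $\sum_b\Gamma_b$ has winding number zero about every $z'\in\cc\setminus K$. For large $N$, the leaf $F^N_{z'}$ misses $L_0$, so $\pi_N(\partial L_0)$ has winding number zero about $z'$. The map $\pi_N$ collapses the $a$-sides. It sends the $b$-side to a path with the same ends as $\Gamma_b$, lying in an arbitrarily small neighborhood of $K_b$. Both this path and $\Gamma_b$ miss a fixed path from $z'$ to $\infty$ in the complement of $K_b$. Replacing one by the other therefore preserves the winding number, and the claim follows.

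Now let $z\in\Gamma_b\setminus(Z\cup A)$ have cluster $\{b,b'\}$. Near $z$, the set $K$ coincides with $\Gamma_b$. Applying the claim on both sides of this arc shows that it is covered an even number of times, and the only other arc that can cover it is $\Gamma_{b'}$. So $\bigcup\Gamma_b$ is cut by $Z\cup A$ into finitely many segments, each lying on exactly the two arcs named by its cluster. Label each segment by that cluster.

It remains to inspect the ends of the segments. Exactly one ends at $a\in A$, and it has label $c(a)$. At a point with a cluster $\{i,j,k\}$, each of $\Gamma_i,\Gamma_j,\Gamma_k$ uses zero or two segment ends. So either nothing passes through the point, or one edge passes through with constant label, or there is a trivalent vertex as in Definition~\ref{defn:chart}(2). At a point $z$ with two clusters, each cluster contributes at most one edge passing through. The two slits of each cluster join up at the puncture to form a loop through $(z,\infty)$ in the sphere obtained from $P_z$ by filling in its punctures. These two loops meet nowhere else, so they do not cross at that point. Hence the two chords are disjoint.
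\end{proof}

\subsection{The Topology of the Chart}

We next place a copy of $S(\ch)$ near $L_0$. The set $K$ has empty interior, so we may choose a \dfn{test point} outside $K$ in each bounded component of $\cc\setminus\ch$. Choose $\epsilon_0$ so that, for large $N$, the leaves over the test points miss $U_{\epsilon_0}$. Apply Lemma~\ref{lem:limit}(3) at each point of $\ch$, with $\epsilon<\epsilon_0$, and subdivide the edges into segments that each lie in one of the resulting neighborhoods. Make every vertex and crossing a subdivision point, and use its own neighborhood for the adjacent segments. For the rest of this section, perturb $\ch$ to be smooth and fix a large $N$.

Over each subdivision point of an edge labeled $\{b,b'\}$, join the marked points $b$ and $b'$ by an arc in the leaf that otherwise avoids the slits. Take this arc in the smaller of the nested cluster disks belonging to the adjacent segments. Over a trivalent vertex, choose the three arcs to bound a triangle in the cluster disk. Over a crossing, the two arcs lie in disjoint disks. Such arcs in a cluster disk are unique up to isotopy, so we may interpolate along the segments. The arcs and triangles form an embedded surface $S\subset U_{\epsilon_0}$ homeomorphic to $S(\ch)$, which $\pi_N$ maps onto $\ch$. Let $f\colon S\to L_0$ be the cotangent projection.

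\begin{lem}\label{lem:topology}
The map $f$ is a bijection on components and has degree one mod $2$ on each. It induces isomorphisms on absolute and relative homology with $\zz/2$ coefficients, and $f^*w_1(L_0)=w_1(S)$. In particular, $S$ is homeomorphic to $L_0$.
\end{lem}

\begin{proof}
The map $f$ fixes the corners $(a,b)$ and sends each side of $S$ into the corresponding side of $L_0$. So it matches the boundary circles bijectively, with degree one on each. The boundary of a component of $S$ maps to a non-empty, null-homologous union of boundary circles in one component of $L_0$, and hence to its whole boundary. This proves the first assertion, and by duality $f_*$ is onto $H_1(L_0;\zz/2)$.

A non-zero class in $H_1(S;\zz/2)$ maps under $\pi_N$ to a non-zero cycle in $\ch$, which has odd winding number about some test point. Since $\pi_N(U_{\epsilon_0})$ misses the test points and $\infty$, the class is non-zero in $U_{\epsilon_0}\simeq L_0$. Thus $f_*$ is an isomorphism, and the relative case follows from the five lemma. A degree one map that induces an isomorphism preserves the mod $2$ intersection form, and hence $w_1$.
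\end{proof}

\subsection{Positivity}

\begin{proof}[Proof of Theorem~\ref{thm:chart}]
It remains to show that $\ch$ is positive. Working with one component at a time, we may suppose that $L_0$ is connected. Let $t_+$ and $t_-$ count the positive and the remaining trivalent vertices, so that $t=t_++t_->0$.

The preimage $\tilde S\subset Y$ of $S$ is a closed connected surface made of four copies of $S$. Its first Stiefel--Whitney class is pulled back from $S$, since a loop crosses the mirrors an even number of times, and the same holds for $\tilde L$ and $L_0$. Use coefficients in the orientation system of $\tilde L$. By Lemma~\ref{lem:topology}, $\tilde S$ then has a fundamental class in $H_2(U)$, equal to $d[\tilde L]$ with $d$ odd. As $\tilde L$ is Lagrangian, \eqref{eq:t} gives
\begin{equation}\label{eq:square}
[\tilde S]^2=-d^2\chi(\tilde L)=-4d^2\bigl(\chi(L_0)-n/2\bigr)=2d^2t .
\end{equation}

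We compute the same number by displacing the lifted graph in $\Sigma_1$ and carrying $\tilde S$ along. Over a point of an edge, $\tilde S$ is a circle in the leaf. Where an edge meets its own displacement, we move this circle off itself within the leaf. Over a crossing, the circles are already disjoint. Only the trivalent vertices contribute.

We may assume that the three edges at such a vertex meet at equal angles and are displaced by a translation. The two tripods then cross exactly once. Let $i,j,k$ be the corners of the triangle in counterclockwise order, named so that this crossing involves the edges $e_{ij}$ and $e_{jk}$. The corresponding circles $c_{ij}$ and $c_{jk}$ meet once, over the marked point $j$. Orient the edges away from the vertex, and orient the circles as the boundary of one lift of the triangle. This orients the bands coherently, so the sign of the intersection is
\[
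-(e_{ij}\cdot e_{jk})(c_{ij}\cdot c_{jk}).
\]
The boundary of the triangle turns left at $j$, so $c_{ij}\cdot c_{jk}=1$. Also, $e_{ij}\cdot e_{jk}=-1$ exactly when the vertex is positive. Each vertex has two lifts to $\Sigma_1$, so $[\tilde S]^2=2(t_+-t_-)$. Comparison with \eqref{eq:square} yields $t_-=0$.
\end{proof}

\section{Ribbon Structures on Fillings}
\label{sec:ribbon}

We now prove Theorem~\ref{thm:ribbon}. We first realize $w_1(L_0)$ by arcs that lie on symplectic disks. Compressing along halves of those disks produces an orientable surface to which Theorem~\ref{thm:bo} applies.

Let $D_j\subset\Sigma_j$ be the closure of one sheet over $\Omega_j$. It is a smooth disk. The product $Q=D_1\times D_2$ contains a copy of $L_0$ that meets its faces transversely. Once corners are rounded, $(Q,L_0)$ is diffeomorphic to the original pair $(B^4,L)$.

\begin{lem}\label{lem:disks}
There are disjoint embedded geodesic arcs $c_1,\dots,c_m\subset L_0$, ending perpendicularly on $b$-sides, whose sum is dual to $w_1(L_0)$. There are also disjoint embedded symplectic disks $\Delta_1,\dots,\Delta_m\subset Q$ with $\Delta_i\cap L_0=c_i$. Near $L_0$, the disk $\Delta_i$ consists of the covectors tangent to $c_i$. Its boundary lies in $(\operatorname{int}D_1)\times\partial D_2$, where $\Delta_i$ meets the horizontal barrier curves positively and transversely.
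\end{lem}

\begin{proof}
On each edge of $\ch$ outside a spanning forest, choose a point $z_i$ of weight one. Its cluster disk lifts to an annulus whose core is reversed by $\iota$. So the lift $\tilde P_i$ of $P_{z_i}$ over $D_1$ has two ends, asymptotic to the two orientations of a closed geodesic $\tilde c_i$ that is reversed by $\iota$. By Lemma~\ref{lem:limit}, this geodesic crosses two $b$-mirrors once each and crosses no other mirror. It is therefore the double of an arc $c_i\subset L_0$ perpendicular to two $b$-sides. Half of the cluster disk is a homotopy from $c_i$ to the arc of $S$ that cuts across the chosen edge. By Lemma~\ref{lem:topology}, the $c_i$ form a basis of $H_1(L_0,\partial L_0;\zz/2)$. In particular, they are distinct, and none is an $a$-side.

The ends of $\tilde P_i$ converge, in $C^1$ for the cylindrical metric, to the two halves of the cylinder of covectors tangent to $\tilde c_i$. Cut them off equivariantly so that they agree with this cylinder very near $\tilde L$, and add $\tilde c_i$. We obtain a closed immersed surface $F_i$ with the genus of a leaf. The modification is $C^1$-small, so $F_i$ is symplectic and meets the barrier curves as a leaf does.

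The surface $F_i$ is homologous to a leaf. Indeed, the two differ by a torus mapped into $U\simeq\tilde L$, and such a torus is null-homologous because $\tilde L$ is hyperbolic. The orbits involved are simple and distinct, so the only multiple points of $\bigcup F_i$ are crossings of the geodesics. These are transverse and positive, since the cylinders are $J_N$-holomorphic. As $F_i\cdot F_j=0$, the surfaces are disjoint, and by adjunction each is embedded. Set $\Delta_i=F_i\cap Q$, and keep only those indices needed to represent the dual of $w_1(L_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ribbon}]
\textbf{Compression.} Orient $L_0\setminus\bigcup c_i$ so that the orientation reverses across every $c_i$. The two sides of $c_i$ then induce the \emph{same} boundary orientation on it. Take Fermi coordinates $(s,u)$ along $c_i$, with $s$ increasing in this direction. Then
\[
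\omega=dp_s\wedge ds+dp_u\wedge du,\qquad \Delta_i=\{u=p_u=0\}
\]
near $c_i$, and the faces of $Q$ are level sets of $s$. Let $H_i$ be the half of $\Delta_i$ that leaves $c_i$ in the direction $p_s>0$.

Remove a thin strip about $c_i$ from $L_0$, and attach two parallel copies of $H_i$ along its long edges. Round each crease as the product of the $s$-interval with a curve in the $(u,p_s)$-plane, along which $p_s$ does not decrease as one moves from $L_0$ into $H_i$. Doing this for all $i$ yields an embedded oriented surface $M\subset Q$ with $\omega|_M\ge0$. Conversely, pushing the strips across the half-disks $H_i$ exhibits $L_0$ as $M$ with $m$ bands attached along the boundary. So it suffices to show that $M$ is quasipositive.

\textbf{Perturbation.} Identify each $D_j$ with a round disk by an area-preserving map that takes the $x$-axes to radii near the boundary, and use polar coordinates $(r_j,\theta_j)$. Near each corner of $M$, both angles are constant on $M$. Call the part of $\partial Q$ over $\partial D_j$ the $j$th face. Along the oriented boundary of $M$ in that face, $\theta_j$ does not decrease: it is constant on the sides of $L_0$, monotone with $p_s$ on the rounded creases, and strictly increasing on the copies of the $H_i$.

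Choose a vector field $V_0=g_1\partial_{\theta_1}+g_2\partial_{\theta_2}$ supported near $\partial M$. We require $g_j$ to have positive derivative along $\partial M$ in the $j$th face wherever $\theta_j$ is stationary. This is possible because a boundary circle contained in one face must run over some $H_i$. Near each corner, we take $g_j=\text{const}\pm(r_2-r_1)$ for both $j$, with the sign that increases along $\partial M$. Near the corners, $d(i_{V_0}\omega)$ then restricts to the positive form $\pm(r_1+r_2)\,dr_1\wedge dr_2$ on $M$.

Pick a $2$-form $\eta$ on $M$, zero near the corners, with $d(i_{V_0}\omega)+\eta>0$ everywhere. The arcs $c_i$ are homologically independent and so do not separate; hence every component of $M$ contains an $a$-side. Choose a short arc in one such side for each component. Then $\eta$ has a primitive $\beta$ that vanishes near the corners and at all boundary points outside these arcs, and that annihilates the $r_1$-direction along them. Extend $\beta$ over $Q$ so that on $\partial Q$ it is supported near the arcs and annihilates $TD_1$. Its $\omega$-dual vector field $V_1$ is tangent to the faces and annihilates $\theta_j$ on the $j$th face. Flow $M$ along $V_0+V_1$ for a short time. It becomes symplectic, and $\theta_j$ now has positive derivative along $\partial M$ in the $j$th face. Near a corner, both angles increase along $\partial M$ and along its rounding.

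\textbf{Inflation.} In a thin collar of the $j$th face, the projection $M\to D_j$ now preserves orientation. Add $\sum_j\kappa_j(r_j)\,d\theta_j$ to the standard primitive on $Q$, where $\kappa_j$ is non-decreasing, supported in that collar, and very large at the boundary. After a radial change of coordinates, $Q$ is again a polydisk with its standard primitive. The surface $M$ is still symplectic, and the primitive is now positive along $\partial M$, also after the corners of $Q$ are rounded. Theorem~\ref{thm:bo} completes the proof.
\end{proof}

\section{Fillings from Charts}
\label{sec:construct}

We pass from obstructions to constructions. Call a chart with smooth edges \dfn{balanced} if $\lambda$ integrates to zero around every cycle of its graph. In particular, trees are balanced.

\begin{prop}\label{prop:construct}
If $\arc$ has a balanced positive chart $\ch$, then $\leg_\arc$ has a filling homeomorphic to $S(\ch)$.
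\end{prop}

\begin{proof}
Up to isotopy, there are two arc presentations of size $3$. Both are unknots, and their Thurston--Bennequin numbers sum to $-3$ \cite{DP}. So one of them is the maximal unknot, which bounds a Lagrangian disk. By Theorem~\ref{thm:chart} and \eqref{eq:t}, it is the one that spells a positive triangle.

Choose a tail for every chord of $B$, so that disjoint chords have disjoint tails. To do this, extend the straight chords by rays and correct each integral by a bump in a narrow sector about one of its rays. We may assume that the edges of $\ch$ leave each trivalent vertex $v$ along straight segments in distinct directions. Lemma~\ref{lem:ends} gives a Lagrangian disk $T_v$ with product ends for these three directions and the three chosen tails. Take one radius $R$ for all the $T_v$.

Dilate $\ch$ until the disks of radius $R$ about the trivalent vertices are disjoint and meet only the straight segments. Prolong the boundary edges to infinity along the rays $\rr_+a$. Since $\ch$ is balanced, $\lambda$ has a primitive on the graph. Insert a bump in each ray so that this primitive vanishes near infinity.

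Over the disk about $v$, place the translate of $T_v\cap\{|z|\le R\}$. Over the rest of each edge, place the product of the edge with its tail. The union is a Lagrangian homeomorphic to the interior of $S(\ch)$, and it is embedded by Definition~\ref{defn:chart}(3). For large $|w|$, it consists of products $\gamma_b\times\rr_+b$, where $\gamma_b$ is $\Gamma_b$ with its corners replaced by translated tails. Tails have integral zero, so the integral of $\lambda\oplus\lambda$ over a loop equals that of $\lambda$ over the corresponding cycle of $\ch$, which is zero. For the same reason, $\int_{\gamma_b}\lambda=0$. The Lagrangian is thus exact with product ends, and Lemma~\ref{lem:ends} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slice}]
Necessity is Theorem~\ref{thm:qp}. Conversely, take the picture dual to a van Kampen diagram for the factorization, and discard its closed curves without vertices. The result satisfies (1)--(3) of Definition~\ref{defn:chart} and has $n-2$ trivalent vertices, all positive. The edges whose labels contain $b$ form one arc and possibly some loops. Since $\leg_\arc$ is a knot, these arcs place all of $A$ in one component of the graph. A connected graph with $n$ univalent vertices and all other vertices trivalent has at least $n-2$ trivalent vertices, with equality only for a tree. So the graph is a tree, there are no loops, and Proposition~\ref{prop:construct} gives a Lagrangian disk.
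\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:np}]
By Theorem~\ref{thm:chart} and Proposition~\ref{prop:construct}, we must certify that $\arc$ has a positive chart that is a tree. First guess an abstract labeled tree with leaves $A$ that satisfies the conditions on labels in Definition~\ref{defn:chart}. It has $2n-2$ vertices, and positivity prescribes a cyclic order at each trivalent vertex. It remains to certify that the tree can be drawn with these cyclic orders and with only permitted crossings.

Schaefer, Sedgwick, and \v Stefankovi\v c \cite{SSS} proved that \dfn{weak realizability} is in NP. This problem asks whether a graph can be drawn in the plane so that only pairs of edges from a given list cross. To reduce to it, replace each trivalent vertex by a wheel with $9$ rim vertices, and replace $\partial D$ by a wheel with $3n$ rim vertices. Group the rim vertices into consecutive triples in the prescribed order. Replace each edge of the tree by three edges that join the corresponding triples as an untwisted ribbon would. Allow two of these edges to cross when they come from tree edges with disjoint labels, and allow no other crossings.

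A positive drawing of the tree clearly gives a weak realization. Conversely, in a weak realization on $S^2$, the wheels are embedded and disjoint. The three edges leaving a triple end on one other wheel, so they leave through the same face, and only the face bounded by the rim contains the whole triple. Hence the rims bound disjoint disks that the other edges avoid. Three disjoint arcs between two disks meet their boundaries in opposite cyclic orders, so all the disks are coherently oriented. Reflect if necessary, collapse the small wheels, and keep the middle edge of each triple. This is the required chart.
\end{proof}

We know of no orientable analogue of Example~\ref{ex:unknot}, which suggests the following.

\begin{conj}
If $\arc$ has a positive chart whose surface is orientable, then $\leg_\arc$ has an orientable filling.
\end{conj}

Together with Theorem~\ref{thm:chart}, this would characterize orientable fillability in every genus.

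\end{document}
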